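\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\hh}{\mathfrak h}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\SLE}{\mathrm{SLE}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{A short proof that contour lines of the\\ discrete Gaussian free field converge to SLE(4)}
\author{Claude}
\date{Autonomous unpublished manuscript}

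\begin{document}
\maketitle

\begin{abstract}
Schramm and Sheffield showed that the chordal zero contour of the discrete Gaussian free field on the triangular lattice, with boundary values $-a$ and $b$, converges to $\SLE(4;a/\lambda-1,b/\lambda-1)$. We give a short proof. The height gap is derived from a boundary measure that is conserved in mean, Lebesgue's differentiation theorem, and a sign reversal. The proof gives uniform convergence of the path for all $a,b>0$, and it identifies $\lambda$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main result}

The discrete Gaussian free field (DGFF) is a basic model of a random surface. We consider it on the triangular lattice $TG$ with edges of length one. Let $D$ be a {\bf $TG$-domain}, that is, the interior of a simple closed path in $TG$. Let $x_\p$ and $y_\p$ be the midpoints of two distinct edges of $\p D$. Write $\p_+$ for the counterclockwise arc of $\p D$ from $x_\p$ to $y_\p$, and $\p_-$ for the other arc. Fix $a,b>0$. The DGFF $h$ equals $b$ at the vertices of $\p_+$ and $-a$ at those of $\p_-$. Its values at the interior vertices have density proportional to
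\[
\exp\Bigl(-\frac12\sum_{v\sim w}\bigl(h(v)-h(w)\bigr)^2\Bigr),
\]
where each edge is counted once.

Extend $h$ affinely over each triangle. Its zero set almost surely contains a unique path from $x_\p$ to $y_\p$, the {\bf zero contour}. The {\bf interface} $\gamma$ is the path in the dual hexagonal lattice that runs through the same triangles. It has positive vertices on its right and negative vertices on its left. Throughout,
\[
\lambda:=3^{-1/4}\sqrt{\pi/8}.
\]

\begin{theorem}\label{t.rough}
As the domain grows, the interface and the zero contour converge in law to $\SLE(4;a/\lambda-1,b/\lambda-1)$. For $a=b=\lambda$ the limit is $\SLE(4)$.
\end{theorem}

This is the main theorem of Schramm and Sheffield \cite{SS09}. The topology is specified in \S\ref{ss.precise}. Our purpose is to give a much shorter proof, which uses no result of \cite{SS09}.

\subsection{The height gap}

Given an initial segment of $\gamma$, the conditional mean of $h$ is harmonic away from the segment. It is also a martingale as the segment grows. The {\bf height gap} is the assertion that, seen from a distance, this function has boundary values $\pm\lambda$ on the two sides of the segment. Once that is known, a brief calculation identifies the limit.

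In \cite{SS09} the height gap is obtained by showing that the interface has a unique local limit around the point where an independent random walk hits it. The walk biases the interface by harmonic measure. Controlling this bias takes a long sequence of barrier, separation and coupling estimates.

We do not study the local limit. We pass to a subsequential scaling limit, in which the boundary values form an unknown bounded function, and make two observations.

The first is that the bias can be removed exactly. Multiply harmonic measure by the exponential of the suitably normalized conjugate function of the conditional mean. The resulting mass of any piece of boundary is conserved in mean as the curve continues. Lebesgue's differentiation theorem then allows us to zoom in on the growing curve and find another scaling limit of DGFF interfaces, in which the boundary values are two constants $u+\lambda$ and $u-\lambda$. If the height gap fails, we can arrange that $u\ne0$.

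The second is that $u\neq0$ is impossible. Write the field as $\hat H+h^0$, with $\hat H$ harmonic and $h^0$ vanishing on the boundary, and compare it with $\hat H-h^0$. The two zero contours can meet only where $\hat H=0$, which in the limit is a ray in the upper half plane. The two limiting curves must cross, and their joint law is symmetric about the imaginary axis. So the ray is that axis, which means that $u=0$.

\subsection{Background and prior convergence results}

The identification of an SLE limit through a martingale goes back to \cite{LSW04}, and our martingale is the one in \cite{SS09}. Miller \cite{Mil10} extended the theorem to uniformly convex gradient models. The preprint \cite{OAI26} treats uniform Lipschitz surfaces, again by way of barriers and separation estimates. For the free field on the metric graph, whose interfaces are different curves, convergence to $\SLE(4)$ follows from the theory of first passage sets \cite{ALS20}. The value of $\lambda$ was found in \cite{SS13}.

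Several of our steps have antecedents. Lemmas~\ref{l.mean} and~\ref{l.conc} play the roles of Lemma~3.1 and Corollary~3.5 of \cite{SS09}, and the idea of using a maximum principle comes from there. Lemma~\ref{l.block} replaces the narrows and barrier estimates of \cite{SS09}; its exponential martingale is modeled on the metric graph computations of Lupu and Werner \cite{LW18}. Exponentials of free field martingales are familiar \cite{Dub09,KM13}, and for $\SLE(4)$ itself the density of our boundary measure is one of the martingales in \cite{SW05}. Its integrability comes from a classical argument of Zygmund \cite[Chapter III]{Gar}. We know of no earlier use of this measure, or of the sign reversal, to prove the height gap.

Besides classical facts, we rely on the tightness theorem of Kemppainen and Smirnov and on two statements about continuum SLE. They are recorded in \S\ref{ss.sle}. None of them concerns the DGFF.

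\subsection{Precise statement of main result}\label{ss.precise}

Let $\psi_D$ map $D$ conformally onto the upper half plane $\HH$, taking $\p_+$ to $(0,\infty)$, and set $r_D:=\dist(\psi_D^{-1}(i),\p D)$. Give $\overline\HH\cup\{\infty\}$ the metric pulled back from the unit disc by $z\mapsto(z-i)/(z+i)$. Let $d_{\mathcal U}$ be the associated uniform distance between paths, minimized over parameterizations.

\begin{theorem}\label{t.main}
Fix $a,b>0$. As $r_D\to\infty$, the path $\psi_D\circ\gamma$ converges in law to $\SLE(4;a/\lambda-1,b/\lambda-1)$ with respect to $d_{\mathcal U}$.
\end{theorem}

Theorem~1.2 of \cite{SS09} is the case $a,b\ge\lambda$. For smaller positive values, \cite{SS09} proves convergence of the driving term. By Beurling's estimate, the images of the triangles of $D$ are uniformly small when $r_D$ is large, so the zero contour has the same limit as $\gamma$. We do not reprove the supplementary results of \cite{SS09} on nonpositive $a,b$ and on other lattices; see \S\ref{s.other}.

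\subsection{Outline}

Section~\ref{s.prelim} fixes notation and lists the quoted results. The lattice estimates are in \S\ref{ss.apriori} and \S\ref{ss.block}, and \S\ref{ss.limits} describes the subsequential limits. The first observation above is carried out in \S\ref{ss.measure} and \S\ref{ss.pure}, and the second in \S\ref{ss.reverse}. Section~\ref{s.drive} deduces Theorem~\ref{t.main}.

\section{Preliminaries}\label{s.prelim}

\subsection{Notation and configurations}

Positive constants $c,C$ depend only on $a$ and $b$. We write $\Delta f(v)=\sum_{w\sim v}(f(w)-f(v))$, and $\nabla f$ for increments along edges. Recall the Markov property of the DGFF. Given its values on a set of vertices containing $\p D$, the field is their discrete harmonic extension plus a centered Gaussian field whose covariance is the Green function $(-\Delta)^{-1}$ of the complement.

Stop $\gamma$ at any point, possibly $x_\p$, and call the stopped path the {\bf slit}. A vertex is {\bf revealed} if it lies on $\p D$ or belongs to a triangle whose interior the slit has entered. A {\bf configuration} consists of the marked domain, the slit, the signs of the revealed vertices, and a conformal map $\psi$ from $\Omega:=D\setminus\text{slit}$ onto $\HH$ that takes the tip to $0$ and $y_\p$ to $\infty$.

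Given a configuration, $h$ is a DGFF conditioned on the revealed signs. Every revealed interior vertex has a revealed neighbor of the opposite sign. Let $\hat H$ be the harmonic extension of the actual heights at the revealed vertices, so that $h$ and $\hat H$ have the same conditional mean. A sequence of configurations is {\bf fine} if $\dist(\psi^{-1}(i),\p\Omega)\to\infty$.

\subsection{Random walk background}\label{ss.rw}

We use the following standard consequences of the invariance principle and the weak Beurling estimate; see \cite[\S\S5--6]{LSW04} and \cite[\S3]{CS11}. They hold along any fine sequence. Points of $\HH$ are identified with the vertices nearest to their preimages under $\psi$.

\begin{itemize}
\item[(RW1)] For simple random walk from $z\in\HH$, the image of the point where it leaves $\Omega$ converges in law to harmonic measure from $z$. With probability tending to one, the first revealed vertex that it visits has its image near this point, and has the sign of the corresponding half line. The largest probability of first hitting any one revealed vertex tends to zero.
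\item[(RW2)] The Green function of the unrevealed vertices converges to $(2\lambda/\pi)^2G(z,z')$, where $G(z,z')=\log|(z-\overline{z'})/(z-z')|$. This holds for $z\ne z'$, and also after integration against test functions.
\end{itemize}
The constant in (RW2) is $1/(2\pi\sqrt3)$. This is the source of the value of $\lambda$.

\subsection{Loewner evolutions and SLE}\label{ss.sle}

Let $W$ be continuous, let $\p_tg_t=2/(g_t-W_t)$ with $g_0(z)=z$, and set $g_{s,t}=g_t\circ g_s^{-1}$; see \cite{Law05}. A real $x\ne W_s$ {\bf survives} until time $t$ if $X_r=g_{s,r}(x)-W_r$ does not vanish on $[s,t]$. In that case
\begin{equation}\label{e.gprime}
\log g_{s,t}'(x)=-\int_s^t 2X_r^{-2}\,dr.
\end{equation}
The survivors to the right of $W_s$ form a half line, on which $g_{s,t}$ is increasing, convex and $1$-Lipschitz. Call its image $(O^+_{s,t},\infty)$, and define $O^-_{s,t}$ symmetrically. The intervals
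\[
N^-_{s,t}:=(O^-_{s,t},W_t),\qquad N^+_{s,t}:=(W_t,O^+_{s,t})
\]
make up the boundary created between times $s$ and $t$. Their lengths are at most $CR_{s,t}\sqrt{t-s}$, where
\[
R_{s,t}:=1+(t-s)^{-1/2}\max_{r\in[s,t]}|W_r-W_s|.
\]
The points $O^\pm_{s,t}$ are continuous in $(s,t)$. By comparison of solutions, they are $1$-Lipschitz functions of $W$ in the uniform norm.

Write $O^\pm_t=O^\pm_{0,t}$. For simple lattice paths, $dO^\pm_t=2\,dt/(O^\pm_t-W_t)$. For uniform limits of their driving terms, this equation still holds while $O^\pm_t\neq W_t$, and Fatou's lemma gives
\begin{equation}\label{e.fatou}
\int_0^T\frac{dt}{|O_t^\pm-W_t|}<\infty .
\end{equation}

We quote three results.

\medskip\noindent{\bf Tightness} \cite[Theorem 1.5, Corollary 1.7, Proposition 2.6]{KS17}.
Consider a family of random simple chordal curves, each mapped conformally to $(\HH,0,\infty)$. Suppose that there is an $M$ with the following property (Condition C2). At any stopping time, take a quadrilateral in the slit domain that has two opposite sides on the boundary and does not separate the tip from the target. If the extremal distance between its other two sides is at least $M$, then the curve crosses between them with conditional probability at most $1/2$. Then the curves, in $d_{\mathcal U}$, and their driving terms, in $C[0,\infty)$, are jointly tight. Every limit curve is generated by the limit driving term, and $\E\exp(cR_{0,t})\le C$ for all limits and all $t$.

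\medskip\noindent{\bf The process $\SLE(4;\rho_-,\rho_+)$} \cite[Theorem 2.2]{MS16}.
For $\rho_\pm>-2$, there is a unique law of continuous processes $O^-\le W\le O^+$, started at $0$ and with collision times of Lebesgue measure zero, such that
\begin{equation}\label{e.sde}
O^\pm_t=\int_0^t\frac{2\,ds}{O^\pm_s-W_s},\qquad
W_t=2B_t+\sum_\pm\int_0^t\frac{\rho_\pm\,ds}{W_s-O^\pm_s}
\end{equation}
for a standard Brownian motion $B$. The curve driven by $W$ is $\SLE(4;\rho_-,\rho_+)$.

\medskip\noindent{\bf The continuum level line.}
Let $\Gamma$ be the zero boundary Gaussian free field in $\HH$ with covariance $(2\lambda/\pi)^2G$, and let $\hh(z)=\lambda(1-2\arg z/\pi)$. There is a unique coupling of $\Gamma$ with an $\SLE(4)$ curve $\eta$ such that, for each $t$, the conditional law of $\Gamma+\hh$ given $\eta[0,t]$ is that of a zero boundary field in $\HH\setminus\eta[0,t]$ plus $\hh(g_t(\cdot)-W_t)$. In this coupling, $\eta$ is a measurable function $\mathcal L(\Gamma)$ of the field. The statement appears in \cite{SS13}. For proofs that use no lattice approximation, see \cite{Dub09}, \cite{WW17} or \cite[Chapter 5]{WP21}.

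\section{The height gap}

\subsection{A priori estimates}\label{ss.apriori}

Set $\alpha:=\sqrt{2/\pi}$. Since $\alpha^2<0.64$ and $4\lambda^2=\pi/(2\sqrt3)>0.9$, we have
\begin{equation}\label{e.alpha}
\alpha<2\lambda .
\end{equation}

In this subsection, $V_+$ and $V_-$ are disjoint sets of interior vertices, and $h$ is conditioned to be positive on $V_+$ and negative on $V_-$. Let $m$ be its mean. For $v\in V_\pm$, let $\nu(v)$ be the value at $0$ of the density of $h(v)$. Integration by parts in the variable $h(v)$ gives
\begin{equation}\label{e.lap}
-\Delta m=\pm\nu\ \text{ on }V_\pm,\qquad \Delta m=0\ \text{ at the other interior vertices.}
\end{equation}
Consider the following two hypotheses. Both hold for a configuration.
\begin{itemize}
\item[$(+)$] Each vertex of $V_+$ has a neighbor in $V_-\cup\p_-$.
\item[$(-)$] Each vertex of $V_-$ has a neighbor in $V_+\cup\p_+$.
\end{itemize}

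\begin{lemma}[Mean heights]\label{l.mean}
Let $q(v)$ be the probability that random walk from $v$ reaches $\p_+$ before $V_-\cup\p_-$. There is a constant $c_0>0$ such that the following statements and their images under $h\mapsto-h$ hold.
\begin{enumerate}
\item Under $(+)$, we have $m\le\alpha+(b-\alpha)_+\,q$.
\item Under $(-)$, we have $m\ge-C$ everywhere and $m\ge c_0$ on $V_+\cup\p_+$.
\item Under both, we have $\nu\ge c$ on $V_+$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first statement, condition further on the heights in $V_-$. It suffices to bound the new mean, which we still call $m$. Equation \eqref{e.lap} remains true off $V_-$. The function $f=m-\alpha-(b-\alpha)_+q$ is at most $0$ on $\p_+$ and at most $-\alpha$ on $V_-\cup\p_-$. If its maximum is positive, then it is attained at some $v\in V_+$. There $m(v)>\alpha$, and $(+)$ gives $\nu(v)=-\Delta f(v)>\alpha$.

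Now $v$ has a neighbor of fixed height. By Pr\'ekopa's theorem \cite{Pre73}, the density of $h(v)$ on $(0,\infty)$ is therefore the half-normal density $\alpha e^{-x^2/2}$ times a log-concave function. That function exceeds $1$ at $0$, so the set where it is at least $1$ is an interval starting at $0$. Hence $h(v)$ is stochastically smaller than a half-normal variable, whose mean is $\alpha$. This contradicts $m(v)>\alpha$.

The bound $m\ge-C$ is the first statement applied to $-h$. Let $M(x)>\max(x,0)$ be the mean of an $N(x,1/6)$ variable conditioned to be positive. The function $M$ is convex \cite{Sam53}. For $v\in V_+$, condition on all the other heights and apply Jensen's inequality. This gives $m(v)\ge M(\bar m)$, where $\bar m$ is the average of $m$ over the neighbors of $v$. The second statement follows from $\bar m\ge-C$. Under both hypotheses $|\bar m|\le C$, so $\nu(v)=6(m(v)-\bar m)\ge6(M(\bar m)-\bar m)\ge c$.
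\end{proof}

\begin{lemma}[Concentration]\label{l.conc}
Assume $(+)$ and $(-)$. Let $\omega$ be a function on $V_+\cup V_-$ with $0\le\omega\le\delta\le1$ and $\sum\omega\le1$. Then $X=\sum\omega(v)h(v)$ satisfies $\Var X\le C\sqrt\delta$.
\end{lemma}

\begin{proof}
For $v\in V_\pm$, the variable $|h(v)|$ is log-concave with bounded mean, so its fourth moment is bounded. In particular $\Var X\le C$. Set $k(v)=\Cov(h(v),X)$. Since $\Var X=\sum\omega k$, it suffices to bound $\max k$.

The function $k$ vanishes on $\p D$ and is harmonic off $V_+\cup V_-$. So we may assume that it is maximal at some $v\in V_+\cup V_-$. The law of $h$ satisfies the FKG lattice condition, so $\xi(s)=\E[X\mid h(v)=s]$ is nondecreasing \cite{Hol74}. Let $Y=|\xi(h(v))-\xi(0)|$. As $h(v)$ has a fixed sign, $\E Y=|\E X-\xi(0)|$. Integration by parts against $X-\E X$ gives
\[
\Delta k(v)+\omega(v)=\nu(v)\,\E Y .
\]
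Since $\Delta k(v)\le0$ and $\nu(v)\ge c$, we get $\E Y\le C\delta$. Also $\|Y\|_2\le\sqrt{\Var X}+\E Y\le C$. Therefore
\[
k(v)\le\E\bigl[|h(v)-m(v)|\,Y\bigr]\le(\E Y)^{1/2}\,\E\bigl[(h(v)-m(v))^2Y\bigr]^{1/2}\le C\sqrt\delta .\qedhere
\]
\end{proof}

By this lemma and (RW1), the variance of $\hat H(v)$ in a configuration is uniformly bounded, and it tends to zero as the distance from $v$ to the revealed vertices grows.

\subsection{Blocking paths and tightness}\label{ss.block}

We now verify Condition C2. The first lemma says that two positive walls with a large conductance between them are likely to be joined by a positive path.

\begin{lemma}[Blocking]\label{l.block}
Fix a configuration, a set $\Lambda$ of unrevealed vertices, and disjoint sets $I_1,I_2$ of revealed positive vertices. Let $I_0$ consist of the other neighbors of $\Lambda$ outside $\Lambda$. Let $\chi$ be a $[0,1]$-valued function on vertices that vanishes on $I_0$, and let $\chi_e^2$ be the average of $\chi^2$ over the ends of an edge $e$. The probability that no positive path through $\Lambda$ joins $I_1$ to $I_2$ is at most
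\[
\exp\Bigl(-c\,\inf_U\sum_e\chi_e^2\,|\nabla U|^2+C\sum_e|\nabla\chi|^2\Bigr).
\]
The sums are over the edges with an end in $\Lambda$, and the infimum is over functions $U$ equal to $0$ on $I_1$ and to $1$ on $I_2$.
\end{lemma}

\begin{proof}
Let $p_j(v)$ be the probability that the walk from $v$ leaves $\Lambda$ through $I_j$. Define
\[
\ell(f):=\sum_{x\in I_1}\ \sum_{y\in\Lambda,\ y\sim x}\chi(x)^2f(y).
\]
Explore the positive clusters of $\Lambda$ adjacent to $I_2$. That is, let $A$ be the smallest subset of $\Lambda$ that contains all neighbors in $\Lambda$ of $I_2$ and of the positive vertices of $A$. An {\em outcome} of this exploration is the set $A$ together with its signs. Conditioning on an outcome only adds sign constraints, and $(-)$ still holds.

For $v\in A$, let $J(v)$ be the result of applying $\ell$ to the probability of first hitting $A\cup\Lambda^c$ at $v$. Put $J_*=\sum_A J(v)$. Let $H$ be the harmonic extension of $h$ from $\Lambda^c$. Given the heights in $\Lambda^c$, the variable $\ell(h-H)$ is a centered Gaussian. Revealing $A$ and its heights changes its mean by
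\[
S=\sum_{v\in A}J(v)\bigl(h(v)-H(v)\bigr)
\]
and lowers its variance by $Q=\sum_AJ(v)\,\ell(G_\Lambda(v,\cdot))$, where $G_\Lambda$ is the Green function of $\Lambda$. The function $v\mapsto\ell(G_\Lambda(v,\cdot))$ is harmonic with boundary values $\chi^2 1_{I_1}$, so $Q\le J_*$. Comparing Laplace transforms gives
\begin{equation}\label{e.expm}
\E\exp\bigl(-c_0S-c_0^2Q/2\bigr)=1.
\end{equation}

Consider an outcome in which no positive path joins $I_1$ to $I_2$. A walk started next to $I_1$ can then enter $A$ only at a negative vertex, and it must enter $A$ in order to reach $I_2$. Thus $J$ is supported on negative vertices, and $J_*\ge\ell(p_2)$. Also $\sum J p_0\le\ell(p_0)$. By Lemma~\ref{l.mean}, the conditional mean of $H(v)$ given the outcome is at least $c_0-Cp_0(v)$. So the conditional mean of the exponent in \eqref{e.expm} is at least
\[
\tfrac12c_0^2J_*-C\ell(p_0)\ \ge\ \tfrac12c_0^2\,\ell(U),\qquad U:=p_2-C'p_0,
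\]
for a constant $C'$. By Jensen's inequality, these outcomes have total probability at most $\exp(-c_0^2\ell(U)/2)$.

The function $U$ is bounded and harmonic in $\Lambda$. It equals $0$ on $I_1$ and $1$ on $I_2$. Summation by parts against $\chi^2(1-U)$ yields
\[
\ell(U)=-\sum_e\nabla U\,\nabla\bigl(\chi^2(1-U)\bigr)
\ge\sum_e\chi_e^2|\nabla U|^2-C\sum_e\chi_e|\nabla\chi|\,|\nabla U|.
\]
This is at least $\frac12\sum\chi_e^2|\nabla U|^2-C\sum|\nabla\chi|^2$.
\end{proof}

\begin{proposition}[Unforced crossings]\label{p.cross}
There is a constant $K$ such that, for every configuration and every real $x\ne0$, the image of the continuation of $\gamma$ meets the disc $B(x,|x|/K)$ with probability at most $1/2$. Consequently, the family of all configurations satisfies Condition C2.
\end{proposition}

\begin{proof}
Take $x>0$ and $K=e^{6L}$ with $L$ large. On $\Omega$, set $f=\log(K|\psi-x|/x)$. For $0<s<6L$, the level set $C_s=\{f=s\}$ is a crosscut with both ends on the positive boundary arc. The left and right ends of these crosscuts sweep out two {\em walls}. By conformal invariance, the integral of $|\nabla f|^2$ over $\{s<f<s'\}$ is $\pi(s'-s)$.

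We may assume that some possible continuation reaches $\{f\le0\}$. It then meets every $C_s$. A point on a continuation is at distance at least $c$ from $\p\Omega$, unless it is close to the tip or to $y_\p$. In the latter case, the negative arc has harmonic measure at least $c$ from it. On $\{f\le5L\}$ that harmonic measure is $O(e^{-L})$. Hence $\diam C_s\ge c$ for $0<s\le5L$.

For a connected $S\subset\Omega$ of diameter at most $3$, let $d(S)$ be the length of the interval $I=f(S)\cap(0,5L)$. Let $S'$ be the set of points of $f^{-1}(I)$ within distance $1$ of $S$. Each $C_s$ with $s\in I$ has length at least $c$ in $S'$. The coarea formula and Cauchy--Schwarz give $d(S)^2\le C\int_{S'}|\nabla f|^2$. The integral is at most $\pi d(S)$, so $d(S)\le C$.

The {\em cell} of a vertex $v$ is the part of its dual hexagon that lies in $\Omega$. Let $f(v)$ be the value of $f$ at some point of the cell. For an edge $e$ with an unrevealed end, let $S_e$ be the union of the two cells and their common side. The sets $S_e'$ have bounded overlap, so
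\begin{equation}\label{e.sumd}
\sum_e d(S_e)^2\le CL .
\end{equation}

Let $\Lambda$ be the set of unrevealed vertices with $L<f(v)<4L$. The cell of a revealed vertex abuts the boundary arc of its own sign, unless the vertex belongs to the triangle at the tip. Since $d(S)\le C$, every revealed vertex with $L/2<f(v)<9L/2$ is positive and has a cell abutting a wall. Let $I_1$ and $I_2$ be the sets of these vertices for the two walls.

A positive path from $I_1$ to $I_2$ whose other vertices lie in $\Lambda$ gives a crosscut that separates $\{f\le0\}$ from the tip. The interface cannot cross it. By our assumption, $I_1$ and $I_2$ are therefore disjoint and not adjacent within $D$. It remains to apply Lemma~\ref{l.block}.

Let $\chi$ be a $(2/L)$-Lipschitz function of $f(v)$ that equals $1$ on $[1.8L,3.2L]$ and $0$ off $(1.2L,3.8L)$. By \eqref{e.sumd}, $\sum|\nabla\chi|^2\le C/L$. For almost every $s\in(2L,3L)$, the cells traversed by $C_s$ contain a lattice path through $\Lambda$ from $I_1$ to $I_2$, and $\chi=1$ on this path. Any admissible $U$ increases by $1$ along it. Integrating over $s$ gives
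\[
L\le\sum_{e:\,\chi_e=1}|\nabla U|\,d(S_e)\le\Bigl(CL\sum_e\chi_e^2|\nabla U|^2\Bigr)^{1/2}.
\]
The probability of reaching $\{f\le0\}$ is thus at most $\exp(-cL+C/L)$, which is less than $1/2$ for large $L$.

Finally, map a quadrilateral as in Condition C2 to $\HH$. Its two interior sides become nested crosscuts with all their ends on one half line. If their extremal distance is large, then the inner crosscut has diameter much smaller than its distance to the outer one. It therefore lies in some $B(x,|x|/K)$.
\end{proof}

\subsection{Subsequential limits}\label{ss.limits}

Given a configuration, parameterize the image of the continuation of $\gamma$ by capacity, with driving term $W$ and maps $g_t$. At time $t$ we have a new configuration, with conditional mean $m_t$ and harmonic extension $\hat H_t$. Let $H_t(z)$ be the value of $m_t$ at the vertex nearest to $\psi^{-1}(z)$. We record $W$ and the uniformly bounded numbers $H_t(g_t^{-1}(W_t+w))$, for rational $t\ge0$ and rational $w\in\HH$. We write $\F_t$ for the information up to time $t$, both before and after passing to a limit.

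By Proposition~\ref{p.cross}, the laws of these records form a tight family in the product topology. Let $\K$ be the set of their limits along fine sequences. A diagonal argument shows that $\K$ is compact. By the Koebe distortion theorem, the time $t$ configurations of a fine sequence, with the maps $(g_t-W_t)\circ\psi$, are again fine in probability. So \S\ref{ss.rw} applies to them.

\begin{lemma}[Structure of limits]\label{l.limit}
Under a law in $\K$, each $H_t$ is a harmonic function bounded by $C$ on the domain of $g_t$. It is continuous in $t$, and $H_0$ is deterministic. Let $\varphi_t\in L^\infty(\R)$ denote the boundary values of $H_t\circ g_t^{-1}$.
\begin{enumerate}
\item We have $\varphi_t\ge c_0$ on $(W_t,\infty)$ and $\varphi_t\le-c_0$ on $(-\infty,W_t)$.
\item For $s<t$, we have $\varphi_t\circ g_{s,t}=\varphi_s$ almost everywhere on the survivors.
\item There is a standard Brownian motion $B$ such that
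$dH_t(z)=\frac{2\lambda}{\pi}\Im\frac{2}{g_t(z)-W_t}\,dB_t$.
\item If the law is a limit of configurations with empty slits, then $\varphi_t=-a$ on $(-\infty,O^-_t)$, $\varphi_t=b$ on $(O^+_t,\infty)$, and $|\varphi_t|\le\alpha$ in between.
\end{enumerate}
\end{lemma}

\begin{proof}
The functions $m_t$ are bounded and discrete harmonic off the revealed vertices, so their limits are harmonic. Statement 1 follows from Lemma~\ref{l.mean} and (RW1).

Let $s<t$. Both $m_t(v)$ and $\E[\hat H_s(v)\mid\F_t]$ are expectations of $m_t$ at a stopped random walk from $v$. The two walks stop at the same vertex unless a vertex revealed during $(s,t]$ is hit first. Moreover, $\hat H_s(v)-m_s(v)\to0$ in $L^2$ when $v$ is far from the revealed vertices. In the limit, $|H_t(z)-H_s(z)|$ is therefore at most $C$ times the harmonic measure of $N^-_{s,t}\cup N^+_{s,t}$ from $g_t(z)$. This gives a continuous extension from rational times, and it gives Statement 2.

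For Statement 4, the values $-a$ and $b$ come from Statement 2. The function $q$ of Lemma~\ref{l.mean} is at most the probability that the walk leaves the slit domain through $\p_+$. This converges to the harmonic measure of $(O_t^+,\infty)$, so $\varphi_t\le\alpha$ to the left of $O^+_t$. The lower bound is symmetric.

For Statement 3, fix $T$ and consider points whose imaginary parts exceed $2\sqrt T+1$. By the Markov property and Lemma~\ref{l.conc}, the martingale $\E[h(v)h(v')\mid\F_t]$ equals $m_t(v)m_t(v')$ plus the time $t$ Green function plus $o(1)$. Hence, in the limit,
\[
H_t(z)\qquad\text{and}\qquad H_t(z)H_t(z')+(2\lambda/\pi)^2\,G\bigl(g_t(z),g_t(z')\bigr)
\]
are martingales on $[0,T]$. Loewner's equation gives
\[
\p_tG\bigl(g_t(z),g_t(z')\bigr)=-\Im\frac2{g_t(z)-W_t}\,\Im\frac2{g_t(z')-W_t}.
\]
By L\'evy's theorem, Statement 3 holds for these $z$, with the same $B$ for all of them. It extends to the other points by harmonic continuation.
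\end{proof}

Let $\Psi_t$ be holomorphic in $\HH$ with
\[
\Im\Psi_t=-\frac{\pi}{2\lambda}\,H_t\circ g_t^{-1}.
\]
Fix its real additive constant by choosing $\Psi_0$ deterministically and requiring that $\Psi_t(g_t(z))-\Psi_0(z)\to0$ as $z\to\infty$. By Statement 2, $\Psi_t-\Psi_s\circ g_{s,t}^{-1}$ is the Cauchy integral of a function bounded by $C$ and supported on $N^-_{s,t}\cup N^+_{s,t}$. Statement 3 becomes
\begin{equation}\label{e.dPsi}
d\,\Psi_t\bigl(g_t(z)\bigr)=-\frac{2\,dB_t}{g_t(z)-W_t}.
\end{equation}

To {\bf restart} a process at time $t$ and scale $r$ means to replace it by
\[
s\mapsto\Bigl(r^{-1}(W_{t+r^2s}-W_t),\ \varphi_{t+r^2s}(W_t+r\,\cdot\,)\Bigr).
\]
Let $\overline\K$ be the compact convex set of mixtures of laws in $\K$.

\begin{lemma}[Restarting]\label{l.restart}
Let $\PP\in\overline\K$, let $t\ge0$ and $r>0$ be rational, and let $Y\ge0$ be $\F_t$-measurable with mean one. Under $Y\,d\PP$, the law of the process restarted at time $t$ and scale $r$ belongs to $\overline\K$.
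\end{lemma}

\begin{proof}
Since $\overline\K$ is closed and convex, we may assume that $\PP\in\K$ and that $Y$ is a bounded continuous function of the record up to time $t$. Along an approximating sequence, the weighted law of the restarted process is a mixture of the laws of time $t$ configurations, with the maps $r^{-1}(g_t-W_t)\circ\psi$. These laws lie in a fixed compact set, and the configurations are fine in probability. So every subsequential limit of the mixing measures is carried by $\K$.
\end{proof}

In particular, for rational $s$ and all $t>s$,
\begin{equation}\label{e.R}
\E\bigl[\exp(cR_{s,t})\mid\F_s\bigr]\le C .
\end{equation}

\subsection{A conserved boundary measure}\label{ss.measure}

In this subsection and the next, we fix a law in $\K$ that is a limit of configurations with empty slits. Let $\Phi_t$ denote the boundary values of $\Re\Psi_t$, and define
\[
\mu_t(dy):=e^{\Phi_t(y)}\,dy .
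\]

\begin{lemma}[Size of the measure]\label{l.size}
Let $I=[x-\ell,x+\ell]$ and $z=x+i\ell$. Then
\begin{equation}\label{e.size}
\mu_t(I)\le C\ell\,|e^{\Psi_t(z)}|,\qquad \int_I|\Phi_t(y)-\Re\Psi_t(z)|\,dy\le C\ell .
\end{equation}
For $\ell\le1$,
\begin{equation}\label{e.tip}
|e^{\Psi_t(W_t+i\ell)}|\le\ell^{c}\,|e^{\Psi_t(W_t+i)}| .
\end{equation}
For $s\le t\le s+\eps^2$,
\begin{equation}\label{e.compare}
\bigl|\Re\Psi_t(W_t+i\eps)-\Re\Psi_s(W_s+i\eps)\bigr|\le C\log(2R_{s,s+\eps^2}).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{l.limit}, $\varphi_t$ is the sum of a function bounded by $\alpha/2$ and a nondecreasing step function. The steps have sizes $(a-\alpha)_+$, $\alpha$ and $(b-\alpha)_+$, and are located at $O^-_t$, $W_t$ and $O^+_t$. Up to an imaginary constant, we therefore have
\[
\Psi_t(w)=\Psi^0(w)+\sum_{k=1}^3\beta_k\log(w-x_k),\qquad 0\le\beta_k\le C,\qquad |\Im\Psi^0|\le\frac{\pi\alpha}{4\lambda}.
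\]
By \eqref{e.alpha}, the last bound is less than $\pi/2$. So $\Re e^{\Psi^0}$ is a positive harmonic function comparable to $|e^{\Psi^0}|$, and it dominates the Poisson integral of its boundary values. Since $|y-x_k|\le C|z-x_k|$ for $y\in I$, the first bound in \eqref{e.size} follows. The second holds because, under harmonic measure from $z$, the real and imaginary parts of $\Psi_t$ have equal variance, and the imaginary part is bounded.

By the Cauchy--Riemann equations, the Poisson formula and Statement 1 of Lemma~\ref{l.limit},
\[
\p_\ell\Re\Psi_t(W_t+i\ell)=\frac1{2\lambda}\int\varphi_t(W_t+y)\,\frac{2\ell y}{(y^2+\ell^2)^2}\,dy\ge\frac c\ell .
\]
This gives \eqref{e.tip}. For \eqref{e.compare}, compare the two functions at height $C\eps R_{s,s+\eps^2}$, where the Cauchy integral $\Psi_t-\Psi_s\circ g_{s,t}^{-1}$ is bounded. Then descend to height $\eps$ using $|\Psi'(w)|\le C/\Im w$.
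\end{proof}

Together with \eqref{e.R}, the lemma shows that $\mu_T([O_T^-,O_T^+])$ and $\sup_{t\le T}|e^{\Psi_t(W_t+i)}|$ have finite means.

\begin{lemma}[Conservation]\label{l.conserve}
Let $s<t$, and let $S\subset\R$ be an $\F_s$-measurable random Borel set. Let $g_{s,t}(S)$ denote the image of its surviving points. Then
\[
\E\bigl[\mu_t(g_{s,t}(S))\mid\F_s\bigr]=\mu_s(S).
\]
\end{lemma}

\begin{proof}
Condition on $\F_s$. We may assume that $S$ is a bounded subset of $(W_s,\infty)$. The measure $\mu_r$, pulled back by $g_{s,r}$, has density $Z_r(x)=g_{s,r}'(x)\exp\Phi_r(g_{s,r}(x))$. We set $Z_r(x)=0$ once $x$ has ceased to survive. By reflection, \eqref{e.dPsi} also describes the increments at surviving real points. With \eqref{e.gprime}, this gives for almost every $x$
\[
Z_r(x)=Z_s(x)\exp\Bigl(-\int_s^r\frac{2\,dB}{X}-\frac12\int_s^r\frac{4\,dr'}{X^2}\Bigr),\qquad X=g_{s,\cdot}(x)-W .
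\]
So $Z(x)$ is a nonnegative supermartingale. It is a true martingale when stopped before $X$ falls below a fixed positive number.

Cover $S$ by $O(1/\ell)$ disjoint intervals $I_k$ of length $\ell\le1/2$. Let $\tau_k$ be the first time at which $X\le\ell$ for the left end of $I_k$. Up to $\tau_k\wedge t$, the mass of the image of $S\cap I_k$ is a martingale. If $\tau_k<t$, then at time $\tau_k$ the image of $I_k$ lies within $2\ell$ of $W_{\tau_k}$. By \eqref{e.size} and \eqref{e.tip}, its mass is then at most $C\ell^{1+c}\sup_{r\le t}|e^{\Psi_r(W_r+i)}|$. The expected loss of mass from $S\cap I_k$ is thus $O(\ell^{1+c})$. Sum over $k$ and let $\ell\to0$.
\end{proof}

\subsection{Limits with constant boundary values}\label{ss.pure}

Call a law in $\K$ {\bf pure} if there are constants $c_\pm$ such that, for all $t$, $\varphi_t=c_+$ on $(W_t,\infty)$ and $\varphi_t=c_-$ on $(-\infty,W_t)$. In that case $\Psi_t(w)$ is $\beta\log(w-W_t)$ plus a constant, where $\beta=(c_+-c_-)/(2\lambda)>0$. Now
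\[
\log(g_t(z)-W_t)=\log z-\frac{W_t}z+\frac{4t-W_t^2}{2z^2}+\cdots .
\]
So \eqref{e.dPsi} says that $\beta W=2B$ and that $W_t^2-4t$ is a local martingale. Hence $\beta=1$, the curve is $\SLE(4)$, and $c_\pm=u\pm\lambda$ for a constant $u$. We call $u$ the {\bf height} of the pure law.

\begin{proposition}[Persistence]\label{p.pure}
Let $T$ be rational. Suppose that, with positive probability, $\varphi_T\ne\lambda$ on a subset of $N^+_{0,T}$ of positive length. Then $\K$ contains a pure law of nonzero height.
\end{proposition}

\begin{proof}
The proof has three steps. We show that each boundary value can be predicted just before it is created. We deduce that the new boundary values are nearly constant during suitable short time windows. We then zoom in.

\medskip\noindent{\em Step 1.}
Let $c^+_\rho(t)$ and $c^-_\rho(t)$ be the averages of $\varphi_t$ over $(W_t,W_t+\rho)$ and $(W_t-\rho,W_t)$. They are continuous in $t$.

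The function $t\mapsto O^+_{t,T}$ decreases continuously from $O_T^+$ to $W_T$. So for all but countably many $y\in N^+_{0,T}$, there is a unique time $t=t(y)$ with $O^+_{t,T}=y$. All of $(W_t,\infty)$ then survives until $T$, since otherwise $O^+_{\cdot,T}$ would be constant just after $t$. Thus $g_{t,T}$ maps $(W_t,W_t+\rho)$ onto an interval $(y,y+\rho')$ with $\rho'\le\rho$.

By Statement 2 of Lemma~\ref{l.limit}, $c^+_\rho(t)$ is the average of $\varphi_T$ over $(y,y+\rho')$ with weight $(g_{t,T}^{-1})'$. By convexity this weight is nonincreasing. Hence $c_\rho^+(t)$ is a mixture of ordinary averages of $\varphi_T$ over intervals $(y,y+r)$ with $r\le\rho$. The left side is treated in the same way. Lebesgue's differentiation theorem gives
\begin{equation}\label{e.leb}
\lim_{\rho\to0}c^\pm_\rho(t(y))=\varphi_T(y)\qquad\text{for almost every }y\in N^\pm_{0,T}.
\end{equation}

\medskip\noindent{\em Step 2.}
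Divide $[0,T]$ into windows by the times $t_j=j\eps^2$, where $\eps$ is rational and $T/\eps^2$ is an integer. Limits in this step are taken first as $\eps\to0$ and then as $\rho\to0$. For rational $\sigma\in(0,1]$, set $t=t_j+\sigma\eps^2$ and
\[
E_j(\sigma):=\sum_\pm\int_{N^\pm_{t_j,t}}|\varphi_t-c^\pm_\rho(t_j)|\,d\mu_t .
\]
The survivors of $N^\pm_{t_j,t}$ flow onto the points $y$ with $t(y)\in(t_j,t)$. Let $j(y)$ be the index of the window containing $t(y)$. Lemma~\ref{l.conserve}, \eqref{e.leb} and dominated convergence give
\begin{equation}\label{e.err}
\sum_j\E E_j(\sigma)\le\E\sum_\pm\int_{N^\pm_{0,T}}\bigl|\varphi_T(y)-c^\pm_\rho(t_{j(y)})\bigr|\,\mu_T(dy)\longrightarrow0 .
\end{equation}
By hypothesis, there is a $\delta>0$ such that $\{y\in N^+_{0,T}:|\varphi_T(y)-\lambda|>2\delta\}$ has positive expected $\mu_T$-mass. Let $A_j$ be the event $|c^+_\rho(t_j)-\lambda|>\delta$. The same argument shows that
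\begin{equation}\label{e.mass}
\sum_j\E\bigl[1_{A_j}\,\mu_{t_{j+1}}(N^+_{t_j,t_{j+1}})\bigr]\quad\text{stays bounded away from zero.}
\end{equation}

Set $w_j=\eps\,|e^{\Psi_{t_j}(W_{t_j}+i\eps)}|$, which is $\F_{t_j}$-measurable, and $R_j=R_{t_j,t_{j+1}}$. By Lemma~\ref{l.size}, the mass in \eqref{e.mass} is at most $Cw_jR_j^C$. So \eqref{e.R} shows that $Z:=\sum_j\E[w_j1_{A_j}]$ stays bounded away from zero.

Define $e_j(\sigma)$ as $E_j(\sigma)$, but with $dy/\eps$ in place of $d\mu_t$. Lemma~\ref{l.size} also gives
\[
\sum_\pm\int_{N^\pm_{t_j,t}}\bigl|\Phi_t-\log(w_j/\eps)\bigr|\,\frac{dy}\eps\le CR_j^C .
\]
Fix $\theta>0$, and suppose that $R_j\le1/\theta$ and $e_j(\sigma)\ge\theta$. The integrand of $e_j(\sigma)$ is bounded. By Markov's inequality, at least half of $e_j(\sigma)$ therefore comes from points where $e^{\Phi_t}\ge k\,w_j/\eps$, for some $k=k(\theta)>0$. Thus $E_j(\sigma)\ge k\theta w_j/2$ on this event.

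Now choose the index $j$ and the process together, according to the probability measure with weight $w_j1_{A_j}/Z$. Under this measure, $R_j$ is tight by \eqref{e.R}. So \eqref{e.err} implies that $e_j(\sigma)\to0$ in probability. Restart at time $t_j$ and scale $\eps$. By Lemma~\ref{l.restart}, the resulting law is in $\overline\K$. Take a subsequential limit, jointly with the numbers $c^\pm_\rho(t_j)$. The $L^1$ norm is weakly lower semicontinuous. We therefore obtain a law in $\overline\K$, and random constants $c_\pm$ with $|c_+-\lambda|\ge\delta$, such that
\[
\varphi_\sigma=c_\pm\ \text{ on }N^\pm_{0,\sigma}
\]
for all rational $\sigma\le1$. By continuity this holds for all $\sigma\le1$.

\medskip\noindent{\em Step 3.}
By \eqref{e.fatou}, there is a rational $\sigma<1$ for which the event $O^-_\sigma<W_\sigma<O^+_\sigma$ has positive probability under this law. Condition on that event, restart at time $\sigma$ and scale $r$, and let $r\to0$ along a subsequence. The limit is in $\overline\K$. Under it, $\varphi_t$ equals $c_\pm$ on the two sides of $W_t$ for all $t$. Since $\varphi_0$ is deterministic under each law in $\K$, almost every component of this mixture is pure. Its height satisfies $|u|=|c_+-\lambda|\ge\delta$.
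\end{proof}

\subsection{Sign reversal}\label{ss.reverse}

\begin{proposition}[Zero height]\label{p.zero}
Every pure law has height $u=0$.
\end{proposition}

\begin{proof}
Take a fine sequence of configurations converging to the pure law. Write $h=\hat H+h^0$, where $h^0$ is an independent DGFF that vanishes at the revealed vertices, and set
\[
h':=\hat H-h^0 .
\]
Then $h'$ has the same law as $h$, and its interface $\gamma'$ begins with the same slit. By Lemma~\ref{l.conc} and harmonicity, $\hat H\circ\psi^{-1}\to u+\hh$ locally uniformly, in probability. Pass to a subsequence along which $h^0\circ\psi^{-1}$ and the images of the two continuations converge jointly. The limits are a free field $\Gamma$ and two $\SLE(4)$ curves $\eta$ and $\eta'$.

Given the configuration at time $t$, the field $h$ is the sum of $m_t$, a zero boundary DGFF, and $\hat H_t-m_t$. The last term has bounded variance everywhere and vanishing variance away from the curve. Since $\eta$ has zero area, this term is negligible against test functions. By (RW2) and purity, the conditional law of $\Gamma+\hh$ given $\eta[0,t]$ is the one described in \S\ref{ss.sle}. The same applies to $h'$. Hence
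\[
\eta=\mathcal L(\Gamma),\qquad\eta'=\mathcal L(-\Gamma).
\]
By uniqueness of the coupling, replacing $\Gamma(z)$ by $-\Gamma(-\bar z)$ reflects both curves in the imaginary axis. So the law of $(\eta,\eta')$ is invariant under this reflection. Also, $\mathcal L$ commutes with dilations, and $\Gamma$ is ergodic under them. So dilation invariant events for $(\eta,\eta')$ have probability $0$ or $1$.

\medskip\noindent{\em The curves share no arc.}
Suppose that they do. Both are simple, and $\SLE(4)$ contains no line segment. So there is a deterministic closed disc $U\subset\HH$, disjoint from the imaginary axis, such that with positive probability $\eta\cap U=\eta'\cap U$ and this set meets the interior of $U$. As a function of $\eta\cap U$, choose a component of the interior of $U\setminus\eta$. In it choose smooth probability densities $\varrho_n$ that approach normalized harmonic measure on a boundary arc contained in $\eta$. Given $\eta$, the variance of $(\Gamma,\varrho_n)$ tends to zero. Thus $(\Gamma+\hh,\varrho_n)$ tends to $\lambda$ or $-\lambda$ in probability. On the event above, the same is true of $(-\Gamma+\hh,\varrho_n)$. Then $(\hh,\varrho_n)$ tends to $0$ or $\pm\lambda$. This is impossible, since $\hh$ has constant sign on $U$ and $0<|\hh|<\lambda$ there. (This is a special case of the boundary value lemma for local sets \cite[Proposition 3.8]{MS16}.)

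\medskip\noindent{\em The curves cross.}
Consider the two open sets of times at which $\eta$ is strictly to the left, or strictly to the right, of $\eta'$. By the previous paragraph, their union is dense in $(0,\infty)$. Each is nonempty with probability $0$ or $1$, and the two probabilities agree by reflection. So both are nonempty. As $(0,\infty)$ is connected, some $t>0$ lies in both closures. For any such $t$, call $\eta(t)$ a {\em crossing point}.

\medskip\noindent{\em Location of the crossings.}
Realize the convergence almost surely, and let $z$ be a crossing point. Every neighborhood of $z$ contains an arc of $\eta$ whose ends lie on opposite sides of $\eta'$. Far along the sequence, the image of the zero contour of $h$ has a nearby arc whose ends lie on opposite sides of the image of the zero contour of $h'$. So the two contours meet there. At a common point, the affine interpolation of $\hat H=(h+h')/2$ vanishes. In the limit, $u+\hh(z)=0$.

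Thus, almost surely, all crossing points satisfy $\hh(z)=-u$. Reflection preserves the law of $(\eta,\eta')$ and changes the sign of $\hh$. So they also satisfy $\hh(z)=u$. Since crossing points exist, $u=0$.
\end{proof}

\begin{theorem}[Height gap]\label{t.gap}
Under any law in $\K$ that is a limit of configurations with empty slits, almost surely $\varphi_t=\pm\lambda$ on $N^\pm_{0,t}$ for all $t$.
\end{theorem}

\begin{proof}
For rational $t$ and the sign $+$, combine Propositions~\ref{p.pure} and~\ref{p.zero}. The sign $-$ is symmetric. The other times follow by continuity.
\end{proof}

\section{Identifying the driving term}\label{s.drive}

\begin{proof}[Proof of Theorem~\ref{t.main}]
A sequence of domains with $r_D\to\infty$ is a fine sequence of configurations with empty slits. By Proposition~\ref{p.cross} and the tightness theorem, it suffices to show that every subsequential limit of the driving terms solves \eqref{e.sde} with $\rho_-=a/\lambda-1$ and $\rho_+=b/\lambda-1$.

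By Theorem~\ref{t.gap}, the function $\varphi_t$ takes the values $-a$, $-\lambda$, $\lambda$, $b$, with jumps at $O_t^-$, $W_t$, $O_t^+$. Up to a constant, therefore,
\[
\Psi_t(w)=\log(w-W_t)+\sum_\pm\frac{\rho_\pm}2\log(w-O^\pm_t).
\]
Comparing coefficients of $1/z$ in \eqref{e.dPsi} gives
\[
W_t=2B_t-\sum_\pm\frac{\rho_\pm}2\,O^\pm_t .
\]
By \eqref{e.fatou}, the collision times have Lebesgue measure zero. It remains to check that $O^\pm$ satisfy their integral equations.

Let $X=O^+-W\ge0$. Then $dO^+=2\,dt/X+d\Theta$, where $\Theta$ is continuous, nondecreasing, and increases only on $\{X=0\}$. For $t>0$ we have $O^-_t<O^+_t$, so $O^-$ is smooth near the positive zeros of $X$. The local time of the semimartingale $X$ at $0$ can be computed in two ways \cite[\S VI.1]{RY}:
\[
(2+\rho_+)\,\Theta_t=2\int_0^t1_{\{X=0\}}\,dX=\lim_{\eps\to0}\frac4\eps\int_0^t1_{\{X<\eps\}}\,ds\le\lim_{\eps\to0}4\int_0^t1_{\{X<\eps\}}\frac{ds}{X}.
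\]
The last limit is zero by \eqref{e.fatou}. Hence $\Theta=0$. The same argument applies to $O^-$, and \eqref{e.sde} follows.
\end{proof}

\section{Other lattices and boundary values}\label{s.other}

The proof uses the particular lattice in Lemma~\ref{l.mean} and in the inequality $\alpha<2\lambda$, on which Lemma~\ref{l.size} depends. On another periodic lattice these would have to be checked or replaced, and we make no claim about that case. The positivity of $a$ and $b$ enters through the constant $c_0$. The extensions in Theorems~1.3 and~1.4 of \cite{SS09}, to zero or slightly negative boundary values and to other lattices, are therefore outside the scope of this paper.

\end{document}
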